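\documentclass[letterpaper]{article}
\usepackage{amsmath}
\usepackage{amsfonts}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}{Problem}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}}
\newcommand{\T}{\mathbb{T}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Fourier--Lebesgue series, thin sets and bounded divergence}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The divergence set of an integrable function on the circle consists of the
points where its Fourier series fails to converge. We determine which sets
arise in this way, and how they can be divided into points of bounded and of
unbounded divergence. The criterion is a thinness condition of Wiener type. We
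also prove that every Orlicz class smaller than $L^{1}$ has strictly fewer
divergence sets.
\end{abstract}

\section{Introduction\protect\footnotetext{\noindent 2020
\textit{Mathematics Subject Classification} 42A20, 42A55, 30B30, 46E30.}}

Let $m$ be Lebesgue measure on $\T=\mathbb{R}/\mathbb{Z}$, let $|x|$ be the
distance in $\T$ from $x$ to $0$, and let $e_{n}(x)=e^{2\pi inx}$. For
$f\in L^{1}(\T)$ we put $S_{N}f=\sum_{|n|\leq N}\widehat{f}(n)e_{n}$. We write
$D(f)$ for the set of points at which $(S_{N}f)$ has no finite limit, and
$U(f)$ for the subset on which this sequence is unbounded. Since the partial
sums are continuous, $U(f)$ is a $G_{\delta }$ set and $D(f)$ is a
$G_{\delta \sigma }$ set. Kolmogorov \cite{Kol} found an integrable function
with $U(f)=\T$, and Zeller \cite{Ze} showed that any $G_{\delta }$ set can be
realized as $D(f)=U(f)$. Marcinkiewicz \cite{Ma} gave an example in which
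$D(f)$ has full measure although $U(f)$ is null.

The topological restrictions are not the only ones. There are $F_{\sigma }$
sets which are not the divergence set of any trigonometric series (see
K\"{o}rner \cite{Ko} and Lukashenko \cite{Lu}). This leaves the following
classical question.

\begin{problem}
\label{P1}Which sets have the form $D(f)$, and which pairs of sets have the
form $(D(f),U(f))$, for some $f\in L^{1}(\T)$?
\end{problem}

The description of the sets $D(f)$ is the case $p=1$ of the first open problem
listed by Karagulyan \cite{Ka23}, and the history of the subject is surveyed in
\cite{Ul}. A second question comes from the fact that everywhere divergent
Fourier series occur in classes much smaller than $L^{1}$, for instance in
$L(\log L)^{\alpha }$ when $\alpha <1/2$ (see Konyagin \cite{Kon}, and
\cite{Ga} for recent work).

\begin{problem}
\label{P2}Does the answer to Problem \ref{P1} stay the same if $f$ is required
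to be slightly better than integrable?
\end{problem}

We will settle both questions. An open set $G\subset \T$ will be called
\textit{thin} at a point $x$ if
\begin{equation*}
\int_{G}\frac{dt}{|x-t|}<\infty ,
\end{equation*}
and \textit{thick} at $x$ otherwise. In particular, $G$ is thick at each of its
own points. As usual, $H^{p}$ consists of the functions in $L^{p}(\T)$ whose
Fourier coefficients of negative index vanish.

\begin{theorem}
\label{main}Let $U\subset D\subset \T$. The following are equivalent:\newline
(a) there exists $f\in L^{1}(\T)$ such that $D(f)=D$ and $U(f)=U$;\newline
(b) $D$ is a $G_{\delta \sigma }$ set, and $U$ is the intersection of a
sequence of open sets, each of which is thick at almost every point of
$D$.\newline
When (b) holds, $f$ can be chosen to be real-valued, or to belong to $H^{1}$.
\end{theorem}

\begin{corollary}
\label{conv}A set $E\subset \T$ is the set of convergence of the Fourier series
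of an integrable function if and only if it is an $F_{\sigma \delta }$ set and
can be covered by countably many closed sets $F$ satisfying
\begin{equation*}
\int_{\T\setminus F}\frac{dt}{|x-t|}=\infty \quad
\text{for almost every }x\in F\setminus E.
\end{equation*}
\end{corollary}

Zeller's theorem is the case $D=U$ of Theorem \ref{main}. Cantor sets of
positive measure show how the criterion works when $D\neq U$.

\begin{corollary}
\label{cantor}Let $0<\theta _{n}\leq 1/2$ and $\sum \theta _{n}<\infty $. Let
$F$ be obtained from $[0,1/2]$ by removing, at the $n$th step, an open
concentric arc of relative length $\theta _{n}$ from each remaining
arc.\newline
(i) If $\sum n\theta _{n}=\infty $, then every $F_{\sigma \delta }$ subset of
$F$ is the set of convergence of the Fourier series of an integrable function.
Also, there exists $f\in L^{1}(\T)$ with $D(f)=F$ and
$U(f)=\emptyset $.\newline
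(ii) If $\sum n\theta _{n}<\infty $, then both assertions in (i) are false.
\end{corollary}

The answer to Problem \ref{P2} is negative, however little extra integrability
is demanded.

\begin{theorem}
\label{orlicz}Let $\Phi :[0,\infty )\rightarrow [0,\infty )$ be increasing,
with $\Phi (t)/t\rightarrow \infty $ as $t\rightarrow \infty $. There exists
$f\in L^{1}(\T)$ such that $D(g)\neq D(f)$ for every measurable function $g$
satisfying $\int \Phi (|g|)\,dm<\infty $.
\end{theorem}

Both theorems depend on a constrained form of Kolmogorov's construction. For a
finite interval $\Lambda $ of integers we put
\begin{equation*}
S_{\Lambda }f=\sum_{n\in \Lambda }\widehat{f}(n)e_{n},\qquad
S^{\ast }f=\sup_{\Lambda }|S_{\Lambda }f|.
\end{equation*}

\begin{theorem}
\label{key}There is an absolute constant $C$ with the following property. If
an open set $V$ is thick at every point of a compact set $K$, and
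$0<\varepsilon <1$, then there is a trigonometric polynomial $P$ such
that\newline
(i) $\Vert P\Vert _{1}<\varepsilon $, and $S^{\ast }P\geq 1$ on $K$;\newline
(ii) $|P|<\varepsilon $ and $S^{\ast }P\leq C$ on $\T\setminus V$;\newline
(iii) $S^{\ast }P(x)<\varepsilon $ whenever $\dist(x,K)\geq \varepsilon $.
\end{theorem}

Polynomials satisfying (i) go back to Kolmogorov, as does the device of making
many small masses act together at a frequency which depends on the point. The
difficulty is to have (ii) as well when $K$ lies outside $V$. We will do this
by cutting $V$ into pieces at a variable scale, chosen so that a truncated
potential of $V$ is at most $1$ everywhere and equal to $1$ on $K$.

Two auxiliary facts are also needed. The first accounts for the appearance of
thickness in Theorem \ref{main}, and the second takes care of a null set left
over by the construction.

\begin{proposition}
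\label{nec}Let $f\in L^{1}(\T)$, and suppose that $(S_{N}f)$ is uniformly
bounded on a closed set $F$. Then $(S_{N}f)$ converges at almost every point
where $\T\setminus F$ is thin.
\end{proposition}

\begin{proposition}
\label{null}If $Z$ is a $G_{\delta \sigma }$ set of measure zero, then there
exists $h\in H^{\infty }$, with uniformly bounded partial sums, such that
$D(h)=D(\re h)=Z$.
\end{proposition}

Kahane and Katznelson \cite{KK} showed that every null set is contained in the
divergence set of a continuous function. Exact constructions for certain sets
of logarithmic measure zero are due to Erd\H{o}s, Herzog and Piranian
\cite{EHP}. Analogues of Proposition \ref{null} were proved by Zahorski
\cite{Za} for differentiation, by Kolesnikov \cite{Kle} for radial limits, and
by Karagulyan \cite{Ka11} for operators with a localization property.

We will freely use the Carleson--Hunt inequality
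$\Vert S^{\ast }f\Vert _{2}\leq C\Vert f\Vert _{2}$ and the resulting almost
everywhere convergence of Fourier series in $L^{2}$ (\cite{Ca}, \cite{Hu}).
Other standard facts about Fourier series can be found in \cite{Zy}. Section 2
contains the proof of Theorem \ref{key}, and the other results are established
in Section 3.

\section{Proof of Theorem \protect\ref{key}}

Let $\Vert f\Vert _{A}=\sum |\widehat{f}(n)|$, so that
$S^{\ast }f\leq \Vert f\Vert _{A}$. If $\Lambda =[a,b]$, then
\begin{equation}
S_{\Lambda }f(x)=\int f(t)\,\frac{e_{a}(x-t)-e_{b+1}(x-t)}{1-e_{1}(x-t)}\,dt.
\label{kernel}
\end{equation}
Since $4|s|\leq |1-e_{1}(s)|\leq 2\pi |s|$, this gives
\begin{equation}
S^{\ast }f(x)\leq \frac{1}{2}\int \frac{|f(t)|}{|x-t|}\,dt.  \label{far}
\end{equation}
For $h\in L^{2}(\T)$ we write $\Pi h=\sum_{n\geq 0}\widehat{h}(n)e_{n}$. Off the
support of $h$ we have
\begin{equation}
\Pi h(x)=\int \frac{h(t)}{1-e_{1}(x-t)}\,dt,  \label{cauchy}
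\end{equation}
by (\ref{kernel}) and the Riemann--Lebesgue lemma.

The following lemma is a form of Kislyakov's correction theorem \cite{Ki}. We
include its short derivation, in which the weak type estimate is due to
Vinogradov \cite{Vi}.

\begin{lemma}
\label{kis}There is an absolute constant $C_{0}\geq 1$ such that, for each open
set $V\subset \T$, there is a smooth function $h$, supported in $V$, satisfying
\begin{equation*}
0\leq h\leq 1,\qquad \int h\,dm\geq \frac{m(V)}{4},\qquad
S^{\ast }h\leq C_{0}\text{ on }\T.
\end{equation*}
\end{lemma}

\begin{proof}
We may assume that $V\neq \emptyset $. By the Carleson--Hunt inequality the
operators $T_{N}h=(\Pi (e_{-k}h))_{|k|\leq N}$ are bounded from $L^{2}$ to
$L^{2}(\ell ^{\infty })$, uniformly in $N$. Their adjoints
$T_{N}^{\ast }u=\sum_{k}e_{k}\Pi u_{k}$ are therefore uniformly bounded from
$L^{2}(\ell ^{1})$ to $L^{2}$. By (\ref{cauchy}), $T_{N}^{\ast }$ has kernel
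$(e_{k}(x))_{k}/(1-e_{1}(x-t))$, and the $t$-derivative of this kernel has
$\ell ^{\infty }$ norm $O(|x-t|^{-2})$. The Calder\'{o}n--Zygmund theorem for
operator-valued kernels (see \cite{RRT}) thus provides an absolute constant $C$
such that
\begin{equation*}
m\{|T_{N}^{\ast }u|>\lambda \}\leq
C\lambda ^{-1}\Vert u\Vert _{L^{1}(\ell ^{1})}\qquad (\lambda >0).
\end{equation*}

Let $A\subset V$ be compact, with $m(A)\geq m(V)/2$. The set
\begin{equation*}
\mathcal{H}=\left\{ h:0\leq h\leq 1_{A},\ \int h\,dm\geq m(A)/2\right\}
\end{equation*}
is convex and weakly compact in $L^{2}$. Given $u\in L^{2}(\ell ^{1})$ with
$\Vert u\Vert _{L^{1}(\ell ^{1})}\leq 1$, the indicator function $h$ of
$A\cap \{|T_{N}^{\ast }u|\leq 2C/m(A)\}$ belongs to $\mathcal{H}$ and satisfies
$\re\langle T_{N}h,u\rangle \leq 2C$. By the minimax theorem, a single
$h\in \mathcal{H}$ satisfies this inequality for all such $u$. Hence
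$|S_{\Lambda }h|\leq 4C$ whenever $\Lambda \subset [-N,N)$. We take a weak
limit point of these functions as $N\rightarrow \infty $, and convolve it with
a smooth probability density supported close to $0$.
\end{proof}

\bigskip

Now let $V$, $K$ and $\varepsilon $ be as in Theorem \ref{key}, where we may
assume that $K\neq \emptyset $. We put $\delta =\varepsilon ^{2}/2000$ and
\begin{equation*}
u(x,r)=\int_{V}\frac{dt}{|x-t|+r}\qquad (x\in \T,\ r>0).
\end{equation*}
It is enough to prove the conclusion with $V$ replaced by an open subset. We
first arrange that $V\subset \{\dist(\cdot ,K)<\varepsilon /2\}$, which does not
affect thickness on $K$. By monotone convergence and compactness there exists
$r_{0}>0$ such that $u(\cdot ,r_{0})>2/\delta $ on $K$. Next we intersect $V$
with the set $\{t:|nt|<\delta /2\}$, which has measure $\delta $. As
$n\rightarrow \infty $, the new function $u(\cdot ,r_{0})$ tends to $\delta $
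times the old one, by Fej\'{e}r's lemma, and the convergence is uniform by
equicontinuity. We may thus suppose that
\begin{equation}
m(V)\leq \delta \qquad \text{and}\qquad u(\cdot ,r_{0})>1\text{ on }K.
\label{small}
\end{equation}
No further use will be made of thickness.

We define
\begin{equation*}
\rho (x)=\min \{r\geq r_{0}:u(x,r)\leq 1\}\qquad (x\in \T).
\end{equation*}
It follows from (\ref{small}) that $r_{0}\leq \rho \leq \delta $ and that
\begin{equation}
u(x,\rho (x))\leq 1\quad (x\in \T),\qquad u(x,\rho (x))=1\quad (x\in K).
\label{level}
\end{equation}
Also, $|\rho (x)-\rho (y)|\leq |x-y|$, because $u(y,r+|x-y|)\leq u(x,r)$. The
maximal dyadic arcs $J$ satisfying $20m(J)\leq \inf_{J}\rho $ form a finite
partition $\mathcal{J}$ of $\T$. By considering the parent of such an arc we
see that
\begin{equation}
20m(J)\leq \rho \leq 42m(J)\quad \text{on }J\qquad (J\in \mathcal{J}).
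\label{size}
\end{equation}
Let $h_{J}$ be the function that Lemma \ref{kis} associates with
$V\cap J^{\circ }$. We claim that
\begin{equation}
\sum_{J}S^{\ast }h_{J}\leq 20C_{0}+6\quad \text{on }\T,\qquad
\sum_{J}|\Pi h_{J}|\geq \frac{1}{100}\quad \text{on }K.  \label{two}
\end{equation}

To see this, we fix $x$, and call $J$ \textit{near} if
$\dist(x,J)<\rho (x)/10$ and \textit{far} otherwise. By (\ref{size}) and the
Lipschitz property of $\rho $, a near arc has length between $\rho (x)/50$ and
$\rho (x)/10$. The near arcs thus lie within distance $\rho (x)/5$ of $x$.
Hence there are at most $20$ of them, and together they contribute at most
$2/5$ to $u(x,\rho (x))$. If $t$ belongs to a far arc, then
$|x-t|+\rho (x)\leq 11|x-t|$. The first part of (\ref{two}) now follows from
(\ref{far}) and (\ref{level}).

As $t$ runs through a far arc $J$, the argument of $1-e_{1}(x-t)$ varies by at
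most $\pi m(J)\leq \pi /20$. Moreover, for $s,t\in J$,
\begin{equation*}
|x-t|\leq |x-s|+\rho (s)/20\leq 2\left( |x-s|+\rho (x)\right) .
\end{equation*}
Thus (\ref{cauchy}) yields
\begin{equation*}
|\Pi h_{J}(x)|\geq \frac{1}{7}\int \frac{h_{J}(t)}{|x-t|}\,dt\geq
\frac{1}{56}\int_{V\cap J}\frac{ds}{|x-s|+\rho (x)}.
\end{equation*}
When $x\in K$ the last integrals, taken over all far arcs, add up to at least
$3/5$. This completes the proof of (\ref{two}).

We next attach independent signs to the functions $h_{J}$, at almost no cost in
$L^{1}$ norm. Let $\sigma _{1},\ldots ,\sigma _{L}$ be all the maps from
$\mathcal{J}$ to $\{-1,1\}$, and form the Riesz products
\begin{equation*}
R_{J}(t)=\prod_{l=1}^{L}\left( 1+\sigma _{l}(J)\cos (2\pi 3^{l}t)\right) .
\end{equation*}
These are non-negative and have mean $1$, so $|\widehat{R_{J}}|\leq 1$. Also,
$\Vert R_{J}\Vert _{A}=2^{L}$ and $\widehat{R_{J}}(3^{l})=\sigma _{l}(J)/2$. We
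choose $M$ so that
\begin{equation}
2^{L}\sum_{J}\Vert h_{J}-S_{M}h_{J}\Vert _{A}<\delta .  \label{tail}
\end{equation}
The function $\varphi (t)=\sum_{J}h_{J}(t)R_{J}(qt)$ is non-negative and
supported in $V$, and its integral tends to
$\sum_{J}\int h_{J}\,dm\leq \delta $ as the integer $q$ tends to $\infty $. We
fix $q>2M$ such that $\Vert \varphi \Vert _{1}<2\delta $, and define
\begin{equation*}
P_{0}(t)=\sum_{J}S_{M}h_{J}(t)R_{J}(qt)
=\sum_{n}e_{nq}(t)\sum_{J}\widehat{R_{J}}(n)S_{M}h_{J}(t).
\end{equation*}
Then $\Vert P_{0}-\varphi \Vert _{A}<\delta $. In view of (\ref{far}),
\begin{equation}
\Vert P_{0}\Vert _{1}<3\delta ,\qquad
S^{\ast }P_{0}(x)<3\delta /\varepsilon \quad (\dist(x,K)\geq \varepsilon ).
\label{a}
\end{equation}

The $n$th term in the last expression for $P_{0}$ has its spectrum in
$[nq-M,nq+M]$, and these intervals are disjoint. Any sum $S_{\Lambda }P_{0}$
thus consists of some complete terms and at most two incomplete ones. Outside
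$V$ every $h_{J}$ vanishes, so the moduli of the complete terms add up to less
than $\delta $, by (\ref{tail}). The incomplete terms are controlled by
(\ref{two}). Hence
\begin{equation}
|P_{0}|<\delta \quad \text{and}\quad S^{\ast }P_{0}\leq 40C_{0}+13\qquad
\text{on }\T\setminus V.  \label{b}
\end{equation}

Finally, let $x\in K$. By looking at real and imaginary parts we can find $l$
such that
\begin{equation*}
\Big|\sum_{J}\sigma _{l}(J)\Pi h_{J}(x)\Big|\geq
\frac{1}{2}\sum_{J}|\Pi h_{J}(x)|\geq \frac{1}{200}.
\end{equation*}
Taking $\Lambda =[3^{l}q,3^{l}q+M]$ and using (\ref{tail}) once more, we obtain
\begin{equation}
S^{\ast }P_{0}(x)\geq \frac{1}{400}-\delta \geq \frac{1}{500}.  \label{c}
\end{equation}
By (\ref{a}), (\ref{b}) and (\ref{c}), the polynomial $P=500P_{0}$ has all the
properties required in Theorem \ref{key}.

\section{The remaining proofs}

The next lemma will be used for both Proposition \ref{nec} and Theorem
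\ref{orlicz}.

\begin{lemma}
\label{gap}Let $f\in L^{1}(\T)$ and $s_{0}>0$, and suppose that
$|S_{N}f|\leq M$ on a set $F$ for all $N$. Let $I$ be an open arc, each of
whose endpoints $y$ belongs to $F$ and satisfies
\begin{equation}
F\cap \{t:s\leq |t-y|\leq 2s\}\neq \emptyset \qquad (0<s<s_{0}).  \label{acc}
\end{equation}
Then there is a constant $C$, depending only on $M$, $s_{0}$ and
$\Vert f\Vert _{1}$, such that
\begin{equation*}
S^{\ast }(f1_{I})(x)\leq C\,\frac{m(I)}{\dist(x,I)}\qquad
(x\notin \overline{I}).
\end{equation*}
\end{lemma}

\begin{proof}
Let $y$ be an endpoint of $I$, let $c_{k}=\widehat{f}(k)e_{k}(y)$, and let
$a_{k}=c_{k}e_{k}+c_{-k}e_{-k}$ for $k\geq 1$. If $y+t\in F$, then any sum of
consecutive numbers $a_{k}(t)$ has modulus at most $2M$. When
$2^{-j-4}<s_{0}$ we can choose such a $t$ with
$2^{-j-4}\leq |t|\leq 2^{-j-3}$. We have
\begin{equation*}
i(c_{k}-c_{-k})=a_{k}(t)\csc (2\pi kt)-a_{k}(0)\cot (2\pi kt).
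\end{equation*}
For $2^{j}\leq k<2^{j+1}$ the angle $2\pi k|t|$ lies in $[\pi /8,\pi /2]$, so
both trigonometric factors are bounded and monotone in $k$. Summation by parts
shows that sums of consecutive numbers $c_{k}-c_{-k}$ within this dyadic block
are bounded by $C$. For the remaining $j\geq 0$ the same is true because
$|c_{k}|\leq \Vert f\Vert _{1}$. If we split a summable sequence $(\mu _{k})$
into its even and odd parts, and sum by parts again, we now obtain
\begin{equation}
\Big|\sum_{k\in \mathbb{Z}}c_{k}\mu _{k}\Big|\leq
C\sum_{k\in \mathbb{Z}}|\mu _{k+1}-\mu _{k}|
+C\sum_{j\geq 0}|\mu _{2^{j}}-\mu _{-2^{j}}|.  \label{mult}
\end{equation}

We regard $I$ as an interval in $\mathbb{R}$. Let $\phi $ be smooth and
supported in $I\cap [y-r,y+r]$, with $|\phi ^{(l)}|\leq r^{-l}$ for $l=0,1,2$.
The function $\psi (\xi )=\int_{\mathbb{R}}\phi (y+rs)e^{2\pi i\xi s}ds$
satisfies $|\psi (\xi )|+|\psi ^{\prime }(\xi )|\leq C/(1+\xi ^{2})$, and
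\begin{equation*}
\widehat{f\phi }(n)=r\,e_{-n}(y)\sum_{k}c_{k}\mu _{k},\qquad
\text{where }\mu _{k}=\psi ((k-n)r).
\end{equation*}
The first sum on the right of (\ref{mult}) is at most
$\int |\psi ^{\prime }|$. In the second, the terms with $2^{j}r\leq 1$ are
$O(2^{j}r)$. The other terms involve the values of $\psi $ at points which are
at least $1$ apart, so they also have a bounded sum. Thus
\begin{equation}
|\widehat{f\phi }(n)|\leq Cr\qquad (n\in \mathbb{Z}).  \label{bump}
\end{equation}

We now take a smooth Whitney partition of unity
$1_{I}=\sum_{j\in \mathbb{Z}}\phi _{j}$. Here, with $r_{j}=2^{-|j|}m(I)$, the
support of $\phi _{j}$ lies within distance $r_{j}$ of an endpoint of $I$ and
at distance at least $r_{j}/C$ from both endpoints, and
$|\phi _{j}^{(l)}|\leq Cr_{j}^{-l}$ for $l\leq 2$. Let $d=\dist(x,I)$. On the
support of $\phi _{j}$ we have $|x-t|\geq \max \{d,r_{j}/C\}$, so (\ref{bump})
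applies to a fixed multiple of the function
$t\mapsto d\,\phi _{j}(t)/(1-e_{1}(x-t))$. By (\ref{kernel}),
$S^{\ast }(f\phi _{j})(x)\leq Cr_{j}/d$, and it remains only to sum over $j$.
\end{proof}

\bigskip

\begin{proof}[Proof of Proposition \protect\ref{nec}]
We may assume that $F\neq \emptyset $. If an arc $I$ is at distance $d$ from
$x$, then $\int_{I}|x-t|^{-1}dt$ lies between $\log (1+m(I)/d)$ and $m(I)/d$.
A proper open subset of $\T$ is therefore thin at $x$ if and only if its
components $I$ satisfy
\begin{equation}
\sum_{I}\frac{m(I)}{\dist(x,I)}<\infty .  \label{sum}
\end{equation}

For each integer $\nu \geq 4$, let $W_{\nu }$ be the union of the open arcs
\begin{equation*}
I^{\nu }=\left\{ t:\dist(t,I)<\min \{m(I),1/\nu \}\right\} ,
\end{equation*}
where $I$ runs through the components of $\T\setminus F$. Suppose that
$\T\setminus F$ is thin at $x$. All but finitely many components satisfy
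$2m(I)\leq \dist(x,I)$, and for these
$\int_{I^{\nu }}|x-t|^{-1}dt\leq 6m(I)/\dist(x,I)$. The other arcs $I^{\nu }$
are at positive distance from $x$ when $\nu $ is large. Thus some $W_{\nu }$ is
thin at $x$. It is therefore enough to fix $\nu $, and to prove convergence at
almost every point where $W=W_{\nu }$ is thin.

Every point $y\notin W$ belongs to $F$ and satisfies (\ref{acc}) with
$s_{0}=1/\nu $. Indeed, if $s<1/\nu $ and $[y+s,y+2s]$ were contained in a
component $I$ of $\T\setminus F$, then $y$ would lie in $I^{\nu }$. Hence Lemma
\ref{gap} applies to each component $I$ of $W$. If $W$ is thin at $x$, then
$S_{N}(f1_{I})(x)\rightarrow 0$ for each such $I$, by Riemann's localization
principle. It follows from (\ref{sum}) and dominated convergence that
$S_{N}(f1_{W})(x)\rightarrow 0$. Finally, $f$ is essentially bounded on $F$, by
the Fej\'{e}r--Lebesgue theorem. The Fourier series of $f-f1_{W}$ thus
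converges almost everywhere, by Carleson's theorem.
\end{proof}

\bigskip

For Proposition \ref{null} we need peak polynomials whose partial sums are
dominated by their real parts. The first step of the proof below is related to
Oberlin's interpolation theorem \cite{Ob}.

\begin{lemma}
\label{peak}There is an absolute constant $C_{1}\geq 2$ with the following
property. For each $\eta >0$ there exists $\delta (\eta )>0$ such that, if $A$
is compact and $m(A)<\delta (\eta )$, then some trigonometric polynomial
$p\in H^{\infty }$ satisfies
\begin{equation*}
\Vert p\Vert _{2}<\eta ,\qquad \re p\geq 1\text{ on }A,\qquad
S^{\ast }p\leq C_{1}\re p\leq C_{1}^{2}\text{ on }\T.
\end{equation*}
\end{lemma}

\begin{proof}
Let $B=130C_{0}$. We first show that, if $m(A)<\delta \leq 1/8$, then there is
a trigonometric polynomial $q\in H^{\infty }$ such that
\begin{equation}
\Vert q\Vert _{2}\leq 130\sqrt{\delta },\qquad \re q\geq 1\text{ on }A,\qquad
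S^{\ast }q\leq B\text{ on }\T.  \label{q}
\end{equation}
Let $O\supset A$ be open with $m(O)<\delta $, let $\mu $ be a smooth
probability density supported in $O$, and let $\lambda =1/(8\delta )$. We
denote conjugate functions by a tilde. The holomorphic extension $\Psi $ of
$\mu +i\widetilde{\mu }$ to the unit disc has positive real part, and
$\Psi (0)=1$. The harmonic function
$\frac{1}{2}-\frac{1}{\pi }\arg (\Psi +i\lambda )$ lies between $0$ and $1$,
and its value at $0$ is $\pi ^{-1}\arctan (1/\lambda )\geq 2\delta $. It has
boundary value $0$ at the points outside $O$ where
$\widetilde{\mu }>-\lambda $. Hence
$m\{\widetilde{\mu }\leq -\lambda \}\geq \delta $. Applying Lemma \ref{kis} to
an open subset of $\{\widetilde{\mu }<-\lambda /2\}$ of measure $\delta $, we
obtain a function $h$ with
\begin{equation*}
\int \widetilde{h}\mu \,dm=-\int h\widetilde{\mu }\,dm\geq
\frac{\lambda }{2}\cdot \frac{\delta }{4}=\frac{1}{64}.
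\end{equation*}
This $h$ belongs to the convex set $\mathcal{C}$ of smooth real functions that
satisfy $\Vert h\Vert _{2}^{2}\leq \delta $ and $S^{\ast }h\leq C_{0}$. Since
$\mathcal{C}$ is preserved by mollification, it follows that for every
probability measure $\mu $ on $A$ there exists $h\in \mathcal{C}$ with
$\int \widetilde{h}\,d\mu \geq 1/64$. By the Hahn--Banach theorem, some
$h\in \mathcal{C}$ satisfies $\widetilde{h}>1/65$ on $A$. Now (\ref{q}) holds
with $q=-130iS_{[1,M]}h$ when $M$ is large.

We next fix an integer $L$ such that $c=(B+1)^{2}/L<\min \{1,\eta /2\}$.
Starting from $A_{1}=A$, we choose $q_{l}$ as in (\ref{q}) for the set $A_{l}$,
and put $A_{l+1}=\{S^{\ast }q_{l}\geq 1/L\}$. These compact sets increase, and
$m(A_{l+1})\leq CL^{2}\Vert q_{l}\Vert _{2}^{2}$ by the Carleson--Hunt
inequality. Thus, if $m(A)$ is small enough in terms of $\eta $, we can carry
out $L$ steps with $\Vert q_{l}\Vert _{2}<\eta /2$. Let
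$p=c+L^{-1}\sum_{1}^{L}q_{l}$. Suppose that $x$ lies in exactly $k$ of the sets
$A_{1},\ldots ,A_{L}$. All but at most one of the other $L-k$ indices then
satisfy $S^{\ast }q_{l}(x)<1/L$, so
\begin{equation*}
\re p(x)\geq c+\frac{k-B-1}{L},\qquad S^{\ast }p(x)\leq c+\frac{Bk+B+1}{L}.
\end{equation*}
Hence $S^{\ast }p\leq B\re p$, and the lemma holds with $C_{1}=B+1$.
\end{proof}

\bigskip

\begin{proof}[Proof of Proposition \protect\ref{null}]
We begin with the case where $Z=\bigcap_{k\geq 1}O_{k}$ and each $O_{k}$ is a
proper open subset of $\T$. Let $d_{k}=\dist(\cdot ,\T\setminus O_{k})$. We
choose closed arcs $I_{1},I_{2},\ldots $, of finite total length, which cover
each point of $Z$ infinitely often. Let $\gamma =1/(16C_{1}^{3})$ and
$\varepsilon _{j}=2^{-j}\gamma $. We will construct polynomials $p_{j}$ and
$b_{j}$, and continuous functions $\tau _{j}\geq 0$, and will write
\begin{equation*}
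t_{j}=\sum_{l=1}^{j}\tau _{l},\qquad
E_{j}=\sum_{l=1}^{j}b_{l}-\sin (\gamma t_{j}),
\end{equation*}
with $t_{j}=E_{j}=0$ for $j\leq 0$. The aim is to keep $E_{j}$ small, while
$t_{j}\rightarrow \infty $ precisely on $Z$.

The following choices depend only on the first $j-2$ steps. We define a
continuous function $\phi _{j}:\T\rightarrow [0,1]$ by
\begin{equation*}
\phi _{j}=\min_{k\geq 1}\ \min \left\{ 1,\ jd_{k}+(k-t_{j-2})^{+}\right\} ,
\end{equation*}
and choose a trigonometric polynomial $\chi _{j}$ such that
$|\chi _{j}+\gamma \phi _{j}E_{j-2}|\leq \varepsilon _{j}/(2C_{1}^{2})$.
Starting from $n_{0}=s_{0}=0$, we take an integer $n_{j}>n_{j-1}$ exceeding the
degrees of $\chi _{j},b_{1},\ldots ,b_{j-2}$. We then take $\eta _{j}>0$ and an
integer $s_{j}>s_{j-1}$ such that
\begin{equation*}
8n_{j}\Vert \chi _{j}\Vert _{A}\,\eta _{j}\leq \varepsilon _{j},\qquad
\sum_{s\geq s_{j}}m(I_{s})<\delta (\eta _{j}).
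\end{equation*}
After $j-1$ steps we therefore know both $s_{j}$ and $s_{j+1}$. At the $j$th
step we obtain $p_{j}$ by applying Lemma \ref{peak}, with $\eta =\eta _{j}$, to
$A_{j}=\bigcup \{I_{s}:s_{j}\leq s<s_{j+1}\}$. We let $b_{j}$ be the part of
$\chi _{j}p_{j}$ with frequencies greater than $n_{j}$, and put
$v_{j}=\gamma \phi _{j}p_{j}$ and $\tau _{j}=\re v_{j}$. Then
\begin{equation}
0\leq \tau _{j}\leq \gamma C_{1},\qquad |v_{j}|\leq C_{1}\tau _{j},\qquad
|1-v_{j}|\leq 1-\tau _{j}+\frac{|v_{j}|^{2}}{2}\leq 1-\frac{\tau _{j}}{2}.
\label{v}
\end{equation}

If $\Lambda ^{\prime }=\Lambda \cap (n_{j},\infty )$, then
$S_{\Lambda }b_{j}=\sum_{k}\widehat{\chi _{j}}(k)e_{k}S_{\Lambda ^{\prime }-k}p_{j}$.
Each sum $S_{\Lambda ^{\prime }-k}p_{j}$ that occurs here differs from
$S_{\Lambda }p_{j}$ in at most $4n_{j}$ non-zero terms, each of modulus less
than $\eta _{j}$. Hence
\begin{equation}
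|S_{\Lambda }b_{j}+\gamma \phi _{j}E_{j-2}S_{\Lambda }p_{j}|\leq
\varepsilon _{j}\qquad \text{for every }\Lambda ,  \label{comm}
\end{equation}
and in particular
\begin{equation}
|E_{j}-E_{j-1}+E_{j-2}v_{j}|\leq \gamma \tau _{j}+\varepsilon _{j}.
\label{rec}
\end{equation}

We claim that $|E_{j}|\leq c_{j}$, where
$c_{j}=\frac{1}{4}+\sum_{1}^{j}\varepsilon _{l}\leq \frac{1}{2}$. If this holds
for all smaller indices, then (\ref{v}) and (\ref{rec}) give
$|E_{j-1}-E_{j-2}|\leq \frac{1}{2}\gamma C_{1}^{2}+2\gamma \leq \gamma C_{1}^{2}$,
and so
\begin{align*}
|E_{j}|& \leq |1-v_{j}||E_{j-1}|+|v_{j}||E_{j-1}-E_{j-2}|
+\gamma \tau _{j}+\varepsilon _{j} \\
& \leq c_{j-1}-\tau _{j}/8+(\gamma C_{1}^{3}+\gamma )\tau _{j}
+\varepsilon _{j}\leq c_{j}.
\end{align*}
The claim follows by induction. From (\ref{comm}) we now see that
\begin{equation}
S^{\ast }b_{j}\leq \tfrac{1}{2}C_{1}\tau _{j}+\varepsilon _{j}\leq
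\gamma C_{1}^{2}\leq 1/32.  \label{sb}
\end{equation}

Let $h$ be the formal series $\sum b_{j}$. If $j\geq 2$ and
$n_{j}\leq N<n_{j+1}$, then
\begin{equation*}
S_{N}h=\sum_{l\leq j-2}b_{l}+S_{N}b_{j-1}+S_{N}b_{j},
\end{equation*}
and hence
\begin{equation}
|S_{N}h-\sin (\gamma t_{j-2})|\leq 9/16.  \label{track}
\end{equation}
Thus all the partial sums are bounded by $2$, and $h\in H^{\infty }$.

If $x\notin Z$, then $d_{k}(x)=0$ for some $k$, so $\tau _{j}(x)=0$ as soon as
$t_{j-2}(x)\geq k$. Therefore $\sum \tau _{j}(x)<\infty $, and $(S_{N}h(x))$
converges by (\ref{sb}). If $x\in Z$, then $t_{j}(x)\rightarrow \infty $.
Otherwise we would have $\phi _{j}(x)=1$ for large $j$, and then
$\tau _{j}(x)\geq \gamma $ for infinitely many $j$, because $x$ lies in
infinitely many of the sets $A_{j}$. Since $\gamma t_{j}(x)$ increases in steps
smaller than $1/10$, its sine is infinitely often above $9/10$ and infinitely
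often below $-9/10$. By (\ref{track}), $(\re S_{N}h(x))$ diverges.

In general, $Z$ is a disjoint union of $G_{\delta }$ sets $Z_{1},Z_{2},\ldots $.
Indeed, the difference of two $G_{\delta }$ sets is the intersection of a
$G_{\delta }$ set with an $F_{\sigma }$ set, and the latter is a countable
disjoint union of differences of closed sets. If $h_{k}$ is the function just
constructed for $Z_{k}$, then $\sum 2^{-k}h_{k}$ has the desired properties.
\end{proof}

\bigskip

\begin{proof}[Proof of Theorem \protect\ref{main}]
If (a) holds, then $U$ is the intersection of the open sets
$\{\sup_{N}|S_{N}f|>k\}$. Each of these is thick at almost every point of $D$,
by Proposition \ref{nec}, so (b) holds.

Conversely, let $U=\bigcap_{k\geq 1}G_{k}$ as in (b), and let
$F_{k}=\T\setminus G_{k}$. We may assume that $(F_{k})$ is increasing. To see
this, we replace $F_{n}$ by
\begin{equation*}
\bigcup_{k\leq n}\left\{ x\in F_{k}:|x-y|\geq 1/n\text{ for all }
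y\in F_{1}\cup \ldots \cup F_{k-1}\right\} .
\end{equation*}
These sets increase to $\T\setminus U$. Each is a finite disjoint union of
compact subsets of the original sets $F_{k}$, so its complement is thick
wherever all the original sets $G_{k}$ are thick.

Let $T$ be the set of points of $D\setminus U$ at which every $G_{k}$ is thick.
We choose compact sets $K_{k}\subset T\cap F_{k}$ such that
$m((T\cap F_{k})\setminus K_{k})<1/k$, and put $Y=\bigcup K_{k}$. Then
$Z=D\setminus (U\cup Y)$ is a $G_{\delta \sigma }$ set of measure zero. Also,
let $d_{k}=\dist(\cdot ,F_{k})$, with $d_{k}=1$ if $F_{k}$ is empty, and let
\begin{equation*}
L_{k,j}=\{2^{-j}\leq d_{k}\leq 2^{1-j}\}\qquad (j,k\geq 1).
\end{equation*}
We apply Theorem \ref{key} with $\varepsilon =2^{-j-k}$ in two ways. Let
$P_{k,j}$ be $2^{-k}$ times the polynomial obtained for $V=G_{k}$ and
$K=K_{k}$. Let $Q_{k,j}$ be $k$ times the polynomial obtained for $V=\T$ and
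$K=L_{k,j}$. (When $K$ is empty we use the zero polynomial.) We arrange all
these polynomials in a single sequence $(B_{l})$, and note that
$\sum \Vert B_{l}\Vert _{1}<\infty $.

If $x\in U$, then for each $k$ the point $x$ lies in some $L_{k,j}$. Hence
\begin{equation}
\sup_{l}S^{\ast }B_{l}(x)=\infty \qquad (x\in U).  \label{onU}
\end{equation}
Now let $x\notin U$, so that $x\in F_{k}$ for all large $k$. The inequality
$\dist(x,L_{k,j})<2^{-j-k}$ implies that $2^{-j-1}<d_{k}(x)<2^{2-j}$, so it
holds for only finitely many pairs $(k,j)$. For all other pairs,
$S^{\ast }Q_{k,j}(x)<k2^{-j-k}$. As for the polynomials $P_{k,j}$, we have
\begin{equation*}
\begin{array}{ll}
|P_{k,j}(x)|<2^{-j-k}\text{ and }S^{\ast }P_{k,j}(x)\leq C2^{-k}
\text{ for all }j & \text{if }x\in F_{k}, \\
S^{\ast }P_{k,j}(x)<2^{-j-k}\text{ for all large }j & \text{if }x\notin K_{k}, \\
S^{\ast }P_{k,j}(x)\geq 2^{-k}\text{ for all }j & \text{if }x\in K_{k}.
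\end{array}
\end{equation*}
Since $K_{k}\subset F_{k}$, we conclude that, for $x\notin U$,
\begin{equation}
\sum_{l}|B_{l}(x)|<\infty ,\qquad \sup_{l}S^{\ast }B_{l}(x)<\infty ,\qquad
S^{\ast }B_{l}(x)\rightarrow 0\iff x\notin Y.  \label{offU}
\end{equation}

We now define
\begin{equation*}
g=\sum_{l}\left( e_{N_{l}}B_{l}+e_{2N_{l}}B_{l}+ie_{3N_{l}}B_{l}\right) ,
\end{equation*}
where $(N_{l})$ grows so quickly that the successive polynomials in this series
have their spectra in successive disjoint intervals of positive integers. Then
$g\in H^{1}$. The three copies of $B_{l}$ allow us to control the real part: if
$w\in \mathbb{C}$ and $|\zeta |=1$, then
\begin{equation}
\max \left\{ |\re(\zeta w)|,|\re(\zeta ^{2}w)|,|\re(i\zeta ^{3}w)|\right\}
\geq |w|\sin (\pi /8).  \label{three}
\end{equation}
Indeed, the arguments of these three numbers satisfy
$\alpha _{1}-2\alpha _{2}+\alpha _{3}=\pi /2$ modulo $2\pi $, so they cannot
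all be at distance less than $\pi /8$ from $\pi /2+\pi \mathbb{Z}$.

Each partial sum of $g$ consists of complete polynomials from the series,
followed by at most one incomplete one. In the other direction, each of
$e_{N_{l}}S_{\Lambda }B_{l}$, $e_{2N_{l}}S_{\Lambda }B_{l}$ and
$ie_{3N_{l}}S_{\Lambda }B_{l}$ is a difference of two partial sums of $g$,
whose indices tend to $\infty $ with $l$. It thus follows from (\ref{onU}),
(\ref{offU}) and (\ref{three}) that
\begin{equation*}
U(g)=U(\re g)=U,\qquad D(g)=D(\re g)=U\cup Y.
\end{equation*}
Let $h$ be the function that Proposition \ref{null} provides for $Z$. Its
partial sums are uniformly bounded and $Z$ is disjoint from $U\cup Y$, so both
$g+h$ and $\re(g+h)$ satisfy (a).
\end{proof}

\bigskip

\begin{proof}[Proof of Corollary \protect\ref{conv}]
We apply Theorem \ref{main} with $D=\T\setminus E$. The closed sets in the
corollary are the complements of the open sets in (b), and they cover $E$
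exactly when $U\subset D$. Thickness of $\T\setminus F$ is automatic at points
outside $F$.
\end{proof}

\bigskip

\begin{proof}[Proof of Corollary \protect\ref{cantor}]
The arcs that remain after $n$ steps have a common length $\ell _{n}$
comparable to $2^{-n}$, and each meets $F$ in a set of positive measure. Let
$x\in F$, and let $J_{n}$ be the sibling of the arc of length $\ell _{n}$ that
contains $x$. The arcs $J_{n}$ are disjoint, and $J_{n}$ lies within distance
$4\ell _{n}$ of $x$. Hence, for some $c>0$,
\begin{equation*}
\int_{\T\setminus F}\frac{dt}{|x-t|}\geq
\frac{1}{4}\sum_{n\geq 1}\Big(1-\prod_{k>n}(1-\theta _{k})\Big)\geq
c\sum_{k}(k-1)\theta _{k}.
\end{equation*}
In case (i) the set $\T\setminus F$ is thus thick everywhere, and the first
assertion follows from Corollary \ref{conv}. The second follows from Theorem
\ref{main}, using the open sets $\T\setminus F$ and $\{\dist(\cdot ,F)<1/k\}$.

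In case (ii) we integrate over $x$. Summing over the components $I$ of
$\T\setminus F$, we obtain
\begin{equation*}
\int_{F}\int_{\T\setminus F}\frac{dt\,dx}{|x-t|}\leq
C\sum_{I}m(I)\log \frac{e}{m(I)}\leq
C+C\sum_{n}\theta _{n}\Big(n+\log \frac{1}{\theta _{n}}\Big)<\infty .
\end{equation*}
Thus $\T\setminus F$ is thin almost everywhere on $F$. If $F\setminus U(f)$ is
residual in $F$, then Baire's theorem shows that $(S_{N}f)$ is uniformly
bounded on $F\cap J$ for some arc $J$ of the construction. By Proposition
\ref{nec}, it converges almost everywhere on $F\cap J$. This rules out the pair
$(D(f),U(f))=(F,\emptyset )$. It also shows that a dense $G_{\delta }$ subset
of $F$ of measure zero cannot be a set of convergence.
\end{proof}

\bigskip

\begin{proof}[Proof of Theorem \protect\ref{orlicz}]
We will construct a Cantor set $F$ whose complement is thick only through the
combined effect of very widely separated scales. We start from $[0,1/2]$, with
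$\ell _{0}=1/2$ and $\theta _{0}=\beta _{0}=1$. At the $j$th step each
remaining arc, of length $\ell _{j-1}$, is divided into $q_{j}$ closed arcs of
length $\ell _{j}$, separated by $q_{j}-1$ open gaps of length $w_{j}$, where
\begin{equation*}
w_{j}=\theta _{j}\ell _{j},\qquad \theta _{j}=\frac{1}{j\log q_{j}}.
\end{equation*}
We take $q_{j}\geq 2/\ell _{j-1}$ so large that
$4\theta _{j}\leq \min \{\theta _{j-1},\beta _{j-1}\}$. Then
$\theta _{j}\leq 4^{-j}$ and $1/\ell _{j}\leq q_{j}^{2}$. Next we choose
$T_{j}>0$ such that
\begin{equation*}
t\leq j^{-2}w_{j}\Phi (t)\qquad (t>T_{j}),
\end{equation*}
and a smooth function $\kappa _{j}$ on $\T$ which equals $1/(1-e_{1}(s))$ when
$|s|\geq w_{j}$. We put $L_{j}=(4jT_{j}\Vert \kappa _{j}\Vert _{A})^{2}$. Since
$\Phi (t)/t\rightarrow \infty $, we can complete the $j$th step by choosing
$\beta _{j}>0$ so that
\begin{equation}
\int_{A}|g|\,dm\leq \frac{1}{j^{3}L_{j}}\qquad \text{whenever }
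m(A)\leq \beta _{j}\text{ and }\int \Phi (|g|)\,dm\leq j.  \label{ui}
\end{equation}

The gaps created after the $j$th step have total length at most
$\sum_{k>j}\theta _{k}\leq \beta _{j}$. Each arc of the construction meets the
limit set $F$ in a set of positive measure. If $x\in F$, then the arc of length
$\ell _{j-1}$ containing $x$ has at least $(q_{j}-1)/2$ gaps of the $j$th step
on one side of $x$, and the $k$th of these lies within distance $2k\ell _{j}$
of $x$. These gaps contribute at least
$\frac{1}{2}\theta _{j}\log (q_{j}/2)\geq 1/(4j)$ to the integral of
$|x-t|^{-1}$. Hence $\T\setminus F$ is thick everywhere. Let $E$ be a dense
$G_{\delta }$ subset of $F$ of measure zero. By Corollary \ref{conv} there
exists $f\in L^{1}(\T)$ with $D(f)=\T\setminus E$.

Suppose that $D(g)=D(f)$ and $\int \Phi (|g|)\,dm<\infty $. By Baire's theorem,
$(S_{N}g)$ is uniformly bounded on $F\cap J$ for some arc $J$ of the
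construction. We may assume that $J$ has length $\ell _{j_{0}}$, where
$j_{0}\geq \int \Phi (|g|)\,dm$. For $j>j_{0}$, let $V_{j}$ be the union of the
gaps created inside $J$ at the $j$th step, and let
\begin{equation*}
g_{j}=g1_{V_{j}},\qquad u_{j}=\sum_{j_{0}<k\leq j}g_{k},\qquad
v_{j}=\sum_{k>j}g_{k},\qquad v=\sum_{k>j_{0}}g_{k}.
\end{equation*}
We will show that $S_{N}v\rightarrow 0$ almost everywhere on $F\cap J$.

We first estimate the individual terms $g_{j}$. Every $y\in F\cap J$ satisfies
(\ref{acc}), with $F\cap J$ in place of $F$ and $s_{0}=\ell _{j_{0}}/4$.
Indeed, if $\ell _{j+1}\leq 4s<\ell _{j}$, then the arc of length $\ell _{j}$
containing $y$ contains one of the arcs $y\pm [s,2s]$. The latter cannot lie in
a gap, because $s\geq \ell _{j+1}/4\geq w_{k}$ for all $k>j$. Thus Lemma
\ref{gap} applies to all the gaps in $J$. The set
$\{\dist(\cdot ,V_{j})<jw_{j}\}$ has measure at most $3j\theta _{j}$, so almost
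every $x\in F\cap J$ lies outside it for all large $j$. There are at most
$1/\ell _{j}$ gaps in $V_{j}$, and they are at least $\ell _{j}$ apart. For
such $x$ and $j$ we therefore have
\begin{equation}
S^{\ast }g_{j}(x)\leq
C\Big(\frac{1}{j}+\theta _{j}\log \frac{e}{\ell _{j}}\Big)\leq
\frac{C^{\prime }}{j}.  \label{one}
\end{equation}
After discarding the endpoints of the gaps, we also have, for all large $j$,
\begin{equation}
\dist(x,V_{k})\geq w_{j}\qquad (j_{0}<k\leq j).  \label{away}
\end{equation}

Next we show that the early gaps can matter for only a limited number of values
of $N$. Let $u_{j}^{\prime }=u_{j}1_{\{|g|\leq T_{j}\}}$. Then
$\Vert u_{j}-u_{j}^{\prime }\Vert _{1}\leq w_{j}/j$. The sequence
\begin{equation*}
\alpha _{n}=\sum_{k}|\widehat{\kappa _{j}}(k)|\,
|\widehat{u_{j}^{\prime }}(k+n)|\qquad (n\in \mathbb{Z})
\end{equation*}
has $\ell ^{2}$ norm at most $T_{j}\Vert \kappa _{j}\Vert _{A}$, so at most
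$L_{j}$ of its terms exceed $1/(4j)$. If $x$ satisfies (\ref{away}), then
(\ref{kernel}) and (\ref{far}) give
\begin{equation*}
|S_{N}u_{j}(x)|\leq \alpha _{-N}+\alpha _{N+1}+\frac{1}{2j}.
\end{equation*}
Thus $|S_{N}u_{j}(x)|\leq 1/j$ unless $N$ belongs to a set $\mathcal{N}_{j}$,
which has at most $L_{j}$ elements and is independent of $x$. For these
exceptional $N$ the later gaps are negligible. Indeed, Kolmogorov's inequality
$m\{|S_{N}\phi |>\lambda \}\leq C\Vert \phi \Vert _{1}/\lambda $ and (\ref{ui})
yield
\begin{equation*}
\sum_{N\in \mathcal{N}_{j}}m\{|S_{N}v_{j}|>1/j\}\leq
CjL_{j}\Vert v_{j}\Vert _{1}\leq Cj^{-2}.
\end{equation*}
By the Borel--Cantelli lemma, almost every $x\in F\cap J$ satisfies
\begin{equation}
\min \left\{ |S_{N}u_{j}(x)|,|S_{N}v_{j}(x)|\right\} \leq 1/j\qquad (N\geq 0)
\label{either}
\end{equation}
for all large $j$.

We fix such a point $x$, and take $k$ so large that (\ref{one}), (\ref{away})
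and (\ref{either}) hold for $j\geq k$. Given $N$, let $j\geq k$ be the least
index such that $|S_{N}v_{j}(x)|\leq 1/k$. This exists because
$\Vert v_{j}\Vert _{1}\rightarrow 0$. If $j=k$, then
$|S_{N}v(x)|\leq |S_{N}u_{k}(x)|+1/k$. If $j>k$, then
$|S_{N}u_{j-1}(x)|\leq 1/k$ by (\ref{either}), and the identity
$v=u_{j-1}+g_{j}+v_{j}$ gives $|S_{N}v(x)|\leq (C^{\prime }+2)/k$. Since
$S_{N}u_{k}(x)\rightarrow 0$ by localization, and $k$ can be arbitrarily large,
we conclude that $S_{N}v(x)\rightarrow 0$.

On $J$ the function $g-v$ equals $g1_{F\cap J}$, which is essentially bounded by
the Fej\'{e}r--Lebesgue theorem. Localization and Carleson's theorem now show
that $(S_{N}g)$ converges almost everywhere on $F\cap J$. This is impossible,
since $m(F\cap J)>0$ and $m(E)=0$.
\end{proof}

\end{document}
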